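\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cV}{\mathcal{V}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Solvability with a loss of $5/4$ derivatives]{Solvability under condition $(\Psi)$ with a loss of $5/4$ derivatives via localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
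We prove that every pseudodifferential operator of principal type satisfying the Nirenberg--Treves condition $(\Psi)$ is locally solvable with a loss of $5/4$ derivatives. Thus the loss of $3/2$ derivatives, obtained by Lerner after Dencker's resolution of the Nirenberg--Treves conjecture, is not optimal. The proof uses a bounded multiplier whose time derivative defines the norm of a weighted modulation space. Operators that are localized in the Gabor frame are bounded on this space, and this yields a second energy estimate.
\end{abstract}

\maketitle

\section{Introduction}

Much of the $L^2$ theory of pseudodifferential operators can be read from their matrices in the Gabor frame $\{\pi(z)\varphi\}_{z\in\R^{2n}}$. Gr\"ochenig \cite{G} showed that concentration of this matrix near the diagonal characterizes Sj\"ostrand's class, which contains the symbols with bounded derivatives of the Calder\'on--Vaillancourt theorem \cite{CV}. Stockdale and Waters \cite{SW} built a general theory of boundedness and compactness on this property, called localization. The following is a special case of \cite[Theorem 1.1]{SW}; see also \cite{G}.

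\begin{thmA}
Let $s\ge0$ and let $m$ be a $\la z\ra^s$-moderate weight. If $|\la T\pi(z)\varphi,\pi(z')\varphi\ra|\le L(z'-z)$ with $\la z\ra^sL\in L^1(\R^{2n})$, then $T$ is bounded on the modulation space $M^2_m(\R^n)$.
\end{thmA}

Theorem A is an upper bound. In this paper we use localization to prove lower bounds, which govern the existence and regularity of solutions of $Pu=g$.

Let $P$ be a properly supported classical pseudodifferential operator of order $m\in\R$ on an open set $\Omega\subseteq\R^{n+1}$, with principal symbol $p(y,\eta)$. We say that $P$ is of \emph{principal type} if $\partial_\eta p\ne0$ wherever $p=0$ and $\eta\neq0$. It satisfies \emph{condition $(\Psi)$} if there is no smooth homogeneous function $c$ such that $\im(cp)$ changes sign from $-$ to $+$ along an oriented null bicharacteristic of $\re(cp)$ on which $c\ne0$. It is \emph{locally solvable with a loss of $\kappa$ derivatives} if, for all $y_0\in\Omega$ and $s\in\R$, there is a neighborhood $U$ of $y_0$ such that
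\[
\text{for every }g\in H^s_{\rm loc}(\Omega)\text{ there is }u\in H^{s+m-\kappa}_{\rm loc}(\Omega)\text{ with }Pu=g\text{ in }U.
\]
Elliptic operators lose no derivatives, and operators of real principal type lose one.

Nirenberg and Treves \cite{NT} conjectured that $(\Psi)$ characterizes local solvability for operators of principal type. Necessity is due to Moyer and H\"ormander; see \cite[Section 26.4]{H}. Sufficiency with a loss of one derivative was proved for differential operators by Beals and Fefferman \cite{BF}, and in two dimensions by Lerner \cite{L88}. Lerner then showed in \cite{L94} that $(\Psi)$ does not imply a loss of one derivative in general. Dencker \cite{D} proved the conjecture with a loss of two derivatives, which he subsequently lowered to $\frac32+\epsilon$. Lerner \cite{L06} obtained the following result; see also \cite[Chapter 3]{L10}.

\begin{thmB}
If $P$ is of principal type and satisfies condition $(\Psi)$, then $P$ is locally solvable with a loss of $\frac32$ derivatives.
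\end{thmB}

To our knowledge, $\frac32$ has been the best exponent for general smooth symbols since 2006, and it was not known whether it could be lowered. Our main result shows that it can.

\begin{thm}\label{Main}
If $P$ is of principal type and satisfies condition $(\Psi)$, then $P$ is locally solvable with a loss of $\frac54$ derivatives.
\end{thm}

\begin{rem}
Theorem \ref{Main} halves the gap between Theorem B and the exponent $1$, which is excluded by \cite{L94}. We do not determine the optimal loss. In particular, we do not decide whether $1+\epsilon$ suffices for every $\epsilon>0$. The proof does not use Theorem B, and so it is also a short proof of the sufficiency of $(\Psi)$.
\end{rem}

\subsection{The model estimate}
Let $\Lambda\ge1$, and let $f(t,z)$ be real-valued and continuous in $t\in[-T,T]$ with values in $C^\infty(\R^{2n})$. Assume that
\begin{gather}
|\partial_z^\beta f(t,z)|\le C_\beta\Lambda^{2-|\beta|}\quad\text{for all }\beta,\label{Symbol}\\
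f(t,z)>0\ \text{ and }\ s>t\quad\Longrightarrow\quad f(s,z)\ge0.\label{Psi}
\end{gather}
Write $D_t=-i\partial_t$, and let $F(t)=f(t,\cdot)^w$ be the Weyl quantization. The operator $D_t+iF$ is the normal form of $P^*$ at frequencies of size $\Lambda^2$.

\begin{thm}\label{Model}
There are $T_0,C>0$, depending only on $n$ and the $C_\beta$, such that if $T\le T_0$ and $v\in C_c^1((-T,T);L^2(\R^n))$, then
\[
\|v\|_{L^2(\R^{n+1})}\le CT\Lambda^{1/2}\|(D_t+iF)v\|_{L^2(\R^{n+1})}.
\]
\end{thm}

\noindent Theorem B corresponds to the factor $\Lambda$ in place of $\Lambda^{1/2}$.

\subsection{The multiplier}
As in \cite{NT}, we pair the equation with $Mv$, where $M(t)$ is increasing and has approximately the sign of $F(t)$. The use of Wick quantization to preserve monotonicity is due to Lerner; see \cite{L10}. The signed distance to the sign changes of $f$, and its correction by a weight defined through an infimum over earlier and later times, come from Dencker \cite{D} and Lerner \cite{L06}. Our weight $\omega$ is a simplified version of theirs.

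We add three ingredients. First, we truncate the signed distance at a height independent of $\Lambda$, and show that $F$ can still be divided by the resulting bounded multiplier. Second, we smooth with a kernel having polynomial tails. Then $\la M'v,v\ra$ is the squared norm of $v$ in a modulation space with a uniformly moderate weight, and the principle behind Theorem A gives
\[
|\la M'v,Mv\ra|\lesssim\la M'v,v\ra.
\]
Third, this inequality lets us use $tM^2$ as a second multiplier. It bounds $Mv$ by $(D_t+iF)v$ with no loss in $\Lambda$, which is the source of the improvement.

Section \ref{Energy} contains the construction of $M$ and the proof of Theorem \ref{Model}, in a form that tolerates microlocal cutoffs. Section \ref{Application} deduces Theorem \ref{Main}.

\section{Energy estimates on weighted modulation spaces}\label{Energy}

Let $\varphi(x)=2^{n/4}e^{-\pi|x|^2}$ and $\pi(x,\xi)u(y)=e^{2\pi i\xi\cdot y}u(y-x)$. The short-time Fourier transform $Vu(z)=\la u,\pi(z)\varphi\ra$ is an isometry of $L^2(\R^n)$ into $L^2(\R^{2n})$. The Weyl and Wick quantizations are
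\[
\sigma^wu(x)=\iint\sigma\big(\tfrac{x+y}2,\xi\big)e^{2\pi i(x-y)\cdot\xi}u(y)\,dy\,d\xi,
\qquad \sigma^{\rm Wick}=V^*\sigma V.
\]
Recall that $\sigma^{\rm Wick}=(\sigma*W)^w$, where $W(z)=2^ne^{-2\pi|z|^2}$. If $\ell$ is a real affine function, then symplectic covariance gives
\begin{equation}\label{Affine}
\psi_1(\ell)^w\psi_2(\ell)^w=(\psi_1\psi_2)(\ell)^w.
\end{equation}
We refer to \cite{L10} for these facts and for the standard symbolic calculus.

In this section, implicit constants depend only on $n$ and the $C_\beta$. A large parameter $R$ will appear, and we write $\lesssim_R$ when a constant may also depend on $R$. Fix
\[
N=4n+10,\qquad k(z)=c\la z\ra^{-N}\ \text{ with }\int k=1,\qquad K=k*W,
\]
where $\la z\ra=(1+|z|^2)^{1/2}$. The kernel $K$ is positive and radial, has integral one, and satisfies $|\partial^\beta K|\lesssim k$ for every $\beta$.

\subsection{Localization}
We call a weight $\mu$ \emph{moderate} if $\mu(z')\lesssim\mu(z)\la z-z'\ra^N$. By Peetre's inequality, every weight of the form $\mu_0*k$ with $\mu_0\ge0$ is moderate, with a constant independent of $\mu_0$. Put
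\[
\|u\|_\mu^2=\int\mu|Vu|^2\,dz,\qquad \cV u(z)=\int\la z-z'\ra^{-N-2n}|Vu(z')|\,dz'.
\]
Thus $\|\cdot\|_\mu$ is the norm of $M^2_{\sqrt\mu}(\R^n)$.

\begin{defin}
Given $z_0\in\R^{2n}$ and $B>0$, we write $\sigma=O_{z_0}(B)$ if $|\partial^\beta\sigma(z)|\lesssim B\la z-z_0\ra^N$ for every $\beta$, with constants that may depend on $\beta$.
\end{defin}

We use Theorem A in the following pointwise form.

\begin{lemma}\label{Local}
Let $u\in L^2(\R^n)$. If $\sigma_j=O_{z_0}(B_j)$ for $j=1,2$, then
\[
|V(\sigma_1^wu)(z_0)|\lesssim B_1\cV u(z_0),\qquad |V(\sigma_1^w\sigma_2^wu)(z_0)|\lesssim B_1B_2\cV u(z_0).
\]
If $\mu$ is moderate, then $\|\sqrt\mu\,\cV u\|_{L^2}\lesssim\|u\|_\mu$.
\end{lemma}

\begin{proof}
Conjugating by $\pi(z_0)$, we may take $z_0=0$. The operators $B_j^{-1}\bar\sigma_j^w$ act continuously on $\mathcal S(\R^n)$, with uniform bounds. Hence $\psi=B_1^{-1}\bar\sigma_1^w\varphi$ and $\psi=(B_1B_2)^{-1}\bar\sigma_2^w\bar\sigma_1^w\varphi$ both satisfy $|V\psi(z)|\lesssim\la z\ra^{-N-2n}$. The first two bounds follow from $\la u,\psi\ra=\la Vu,V\psi\ra$. The last follows from $\sqrt{\mu(z)}\lesssim\sqrt{\mu(z')}\la z-z'\ra^{N/2}$ and Young's inequality.
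\end{proof}

\subsection{Construction of the multiplier}
All times below lie in $[-T,T]$. Define
\[
S(t)=\bigcup_{s\le t}\{z:f(s,z)>0\},\qquad
\delta(t,z)=\operatorname{dist}(z,S(t)^c)-\operatorname{dist}(z,S(t)).
\]
The function $\delta$ is nondecreasing in $t$. For fixed $t$, either it is $1$-Lipschitz with $|\delta|=\operatorname{dist}(\cdot,\partial S(t))$, or it is identically $\pm\infty$. By \eqref{Psi},
\begin{equation}\label{Sign}
f\ge0\ \text{ where }\delta\ge0,\qquad f\le0\ \text{ where }\delta\le0.
\end{equation}
For $R\ge2$, let $[s]_R=\max(-R,\min(s,R))$, and set
\[
d=[\delta]_R,\qquad e=(1+|f|+|\nabla f|)^{-1},
\]
where $\nabla=\nabla_z$. The functions
\[
d_-(t,z)=\sup_{s\le t}(d-e)(s,z),\qquad d_+(t,z)=\inf_{s\ge t}(d+e)(s,z)
\]
are nondecreasing in $t$ and Lipschitz in $z$, and $d-e\le d_-\le d\le d_+\le d+e$. Their difference is
\begin{equation}\label{Omega}
\omega(t,z)=d_+-d_-=\inf_{t_1\le t\le t_2}\big(d(t_2,z)-d(t_1,z)+e(t_1,z)+e(t_2,z)\big),
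\end{equation}
and $0<\omega\le2e\le2$. Finally, put
\[
b=\frac{T+t}{2T}\,d_++\frac{T-t}{2T}\,d_-.
\]
Then, with the derivative taken in the sense of distributions,
\begin{equation}\label{Monotone}
|b-d|\le\omega,\qquad\partial_tb\ge\frac{\omega}{2T}.
\end{equation}

\begin{defin}
With convolutions taken in $z$, the multiplier and its two weights are
\[
M(t)=(b*k)^{\rm Wick}=(b*K)^w,\qquad w=\omega*k,\qquad a=R^{-1}|f|+|\nabla f|+R^4.
\]
\end{defin}

Since the second derivatives of $f$ are bounded, $a(z')\lesssim a(z)\la z-z'\ra^2$. Thus $a$ and $w$ are moderate, uniformly in $R$. Since $\omega\le2e\lesssim_R1/a$ and $N>2n+2$, we also have
\begin{equation}\label{aw}
a\omega\lesssim_R1,\qquad aw\lesssim_R1.
\end{equation}

The next lemma says that where $\omega$ is small, $\delta$ and $f$ are close to multiples of the same affine function. Its constants do not depend on $R$.

\begin{lemma}\label{Flat}
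There is $\epsilon_0>0$ with the following property. Suppose that $|\delta(t,z_*)|\le1$ and $\epsilon:=\omega(t,z_*)\le\epsilon_0$. Then $\epsilon\gtrsim\Lambda^{-1}$, and there are $\alpha\ge0$ and an affine function $\ell$ with $|\nabla\ell|=1$ such that, for all $z$ and $\beta$,
\begin{align}
|\delta(t,z)-\ell(z)|&\lesssim\epsilon\la z-z_*\ra^2,\label{FlatDelta}\\
|\partial^\beta(f(t,\cdot)-\alpha\ell)(z)|&\lesssim\sqrt{(1+\alpha)\epsilon}\,\la z-z_*\ra^{\max(3-|\beta|,0)}.\label{FlatF}
\end{align}
\end{lemma}

\begin{proof}
Choose $t_1\le t\le t_2$ for which the expression in \eqref{Omega} at $z_*$ is at most $2\epsilon<1$. Then $|d(t_j,z_*)|<2$, so $d(t_j,z_*)=\delta(t_j,z_*)$. By \eqref{Sign}, $f(t_j,\cdot)$ has a zero $y_j$ with $|y_j-z_*|\le2$. If $\nu_j=|\nabla f(t_j,y_j)|$, then
\[
(2\epsilon)^{-1}\le e(t_j,z_*)^{-1}\lesssim1+\nu_j.
\]
For small $\epsilon_0$ this gives $\epsilon^{-1}\lesssim\nu_j\lesssim\Lambda$.

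Let $\ell_j(z)=\nu_j^{-1}\nabla f(t_j,y_j)\cdot(z-y_j)$. By Taylor's formula, $\pm f(t_j,\cdot)>0$ on the open ball of radius $\varrho$ centered at $c_\pm=y_j\pm\varrho\nabla\ell_j$, for some $\varrho\gtrsim\epsilon^{-1}$. The first ball lies in $S(t_j)$ and the second in its complement. Therefore
\[
\varrho-|z-c_+|\le\delta(t_j,z)\le|z-c_-|-\varrho.
\]
Since $|z-c_\pm|\le\varrho\mp\ell_j(z)+|z-y_j|^2/(2\varrho)$, we obtain $|\delta(t_j,z)-\ell_j(z)|\lesssim\epsilon\la z-z_*\ra^2$.

By the monotonicity of $\delta$, the affine function $\ell_2-\ell_1$ is at least $-C\epsilon$ on the unit ball about $z_*$. By the choice of $t_1$ and $t_2$, it is at most $C\epsilon$ at $z_*$. Hence $|\ell_2-\ell_1|\lesssim\epsilon\la z-z_*\ra$. As $\delta(t_1,\cdot)\le\delta(t,\cdot)\le\delta(t_2,\cdot)$, this proves \eqref{FlatDelta} with $\ell=\ell_1$.

We now suppress $t$. Move the origin to a zero of $\delta$ within distance one of $z_*$, so that $f(0)=0$. After changing $\ell$ by a constant of size $O(\epsilon)$ and rotating, we may assume that $\ell(z)=z_1$, where $z=(z_1,z')$. By \eqref{Sign} and \eqref{FlatDelta}, there is $C_*$ such that
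\begin{equation}\label{Parabola}
z_1f(z)\ge0\quad\text{whenever }|z_1|>C_*\epsilon\la z\ra^2.
\end{equation}
Set $\alpha=|\nabla f(0)|$ and $\gamma=\sqrt{(1+\alpha)\epsilon}$. Since $\epsilon\le2e(z_*)$, we have $\epsilon\le\gamma\lesssim1$.

Let $r=c\gamma/\epsilon$, where $c$ is so small that $4C_*\epsilon r<1$. If $\epsilon_0$ is small, then $r\ge1$. For $|z|=r$ and $z_1\ge r/2$, \eqref{Parabola} gives $f(z)\ge0\ge f(-z)$, and hence $|f(z)+f(-z)|\le f(z)-f(-z)$. Taylor's formula yields
\[
|z\cdot\nabla^2f(0)z|\lesssim\alpha r+\Lambda^{-1}r^3.
\]
The norm of a quadratic form is controlled by its values on a fixed spherical cap, so
\[
|\nabla^2f(0)|\lesssim\alpha/r+\epsilon r\lesssim\gamma.
\]
The derivatives of $f$ of order at least three are $O(\Lambda^{-1})$, and hence $O(\gamma)$. Thus \eqref{FlatF} holds with $\nabla f(0)\cdot z$ in place of $\alpha\ell$.

Finally, apply \eqref{Parabola} at the points $(3C_*\epsilon,z')$ with $|z'|\le1$, and at $(1,0)$. This gives $|\nabla_{z'}f(0)|\lesssim\alpha\epsilon+\gamma\lesssim\gamma$ and $\partial_1f(0)\ge-C\gamma$. Hence $|\nabla f(0)-\alpha\nabla\ell|\lesssim\gamma$, and \eqref{FlatF} follows.
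\end{proof}

\subsection{Division by the multiplier}
Define
\[
\Phi(s)=\int[s-z_1]_R\,K(z)\,dz,\qquad G(s)=\frac{s}{\Phi(s)}.
\]
The function $\Phi$ is smooth and odd, with $0<\Phi'<1$ and $|\Phi|<R$. In particular, $G$ is smooth and $G\ge1$. Since $K$ is radial, $[\ell]_R*K=\Phi(\ell)$ for every affine $\ell$ with $|\nabla\ell|=1$.

\begin{lemma}\label{Profile}
Let $R$ be large, let $\iota\in\{1,-1\}$, and put $H(s)=G(s)-\iota s/R$. Then
\[
H(s)\Phi(s)=s\big(1-\iota\Phi(s)/R\big),\qquad H(s)\ge\max(0,1-|s|/R).
\]
Moreover, $|H^{(j)}|\lesssim R^{-1}$ for every $j\ge1$, and $H(s)\lesssim1$ when $\iota s\ge-1$.
\end{lemma}

\begin{proof}
The two displayed statements follow from the definitions, $G\ge1$, and $|\Phi|<R$. Note that $\Phi'(s)=\int_{|s-z_1|<R}K(z)\,dz$.

For $|s|\le R/2$, the function $1-\Phi'$ and its derivatives are $O(R^{-1})$. Since $1/G(s)=\int_0^1\Phi'(rs)\,dr$, we get $G\lesssim 1$ and $|G^{(j)}|\lesssim R^{-1}$ there. For $|s|\ge R/2$, we have $|\Phi|\ge R/4$ and $|\Phi^{(j)}(s)|\lesssim R/|s|$ for $j\ge1$. Thus $|(1/\Phi)^{(j)}|\lesssim(R|s|)^{-1}$, and again $|G^{(j)}|\lesssim R^{-1}$.

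It follows that $H\lesssim1$ on $[-2R,2R]$. For $\iota s\ge2R$, use $H=G(1-\iota\Phi/R)$ together with $G\lesssim|s|/R$ and $1-\iota\Phi(s)/R\lesssim|s|^{2n-N}$.
\end{proof}

\begin{prop}\label{Division}
Let $R$ be large. For all $t$ and $z_0$ there is a number $A_0$, comparable to $a(t,z_0)$ uniformly in $R$, such that for every $u\in L^2(\R^n)$ the inequality
\[
\big|V(Fu+R^4Mu)-A_0V(Mu)\big|\le\frac CR\,a\,\cV(Mu)+C_R\sqrt{aw}\,\cV u
\]
holds at $z_0$. The constant $C$ is independent of $R$.
\end{prop}

\begin{proof}
Suppress $t$, and write $a_0=a(z_0)$, $w_0=w(z_0)$, and $\Delta=|\delta(z_0)|$. Choose $\iota=\pm1$ with $\iota\delta(z_0)\ge0$. If $\Delta<\infty$, take a zero of $\delta$ at distance $\Delta$ from $z_0$. In the unit ball about this zero, choose $z_*$ at which $\omega$ does not exceed its average over the ball, and put $\epsilon=\omega(z_*)$. The definition of $w$ and \eqref{aw} give
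\begin{equation}\label{Eps}
\epsilon\lesssim w_0\la\Delta\ra^N,\qquad a_0\epsilon\lesssim_R\la\Delta\ra^2.
\end{equation}

Call $z_0$ \emph{flat} if $\Delta<\infty$ and $\epsilon<(\Delta+R)^{-4}$. In this case, take $\ell$ and $\alpha$ from Lemma \ref{Flat}. For large $R$, \eqref{FlatDelta} and \eqref{FlatF} give
\begin{equation}\label{AtPoint}
|\ell(z_0)-\delta(z_0)|\le1,\qquad|\nabla f(z_0)-\alpha\nabla\ell|\lesssim\sqrt{1+\alpha}.
\end{equation}
In particular, $1+\alpha$ and $1+|\nabla f(z_0)|$ are comparable. If $z_0$ is not flat, set $\alpha=0$ and omit the terms containing $\ell$. In both cases,
\[
F+R^4M=A^wM+E,
\]
where
\[
A=\iota f/R+R^4+\alpha H(\ell),\qquad E=F(1-\iota M/R)-\alpha H(\ell)^wM.
\]
We take $A_0=A(z_0)$.

\emph{The quotient.} By Lemma \ref{Profile} and \eqref{AtPoint}, we have, uniformly in $R$,
\begin{equation}\label{Quotient}
|f(z_0)|/R+R^4\le A_0\lesssim a_0,\qquad A-A_0=O_{z_0}(a_0/R).
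\end{equation}
To see that $A_0\gtrsim a_0$, it remains to bound $|\nabla f(z_0)|$. If $\Delta\ge R/2$, then $\iota f\ge0$ on the ball of radius $R/2$ about $z_0$, so $|\nabla f(z_0)|\lesssim|f(z_0)|/R+R$. If $\Delta<R/2$ and $z_0$ is not flat, then $|\nabla f(z_0)|\lesssim\epsilon^{-1}+R\lesssim R^4$. If $\Delta<R/2$ and $z_0$ is flat, then $H(\ell(z_0))\ge1/4$, so $|\nabla f(z_0)|\lesssim1+\alpha\lesssim A_0$.

By \eqref{Quotient} and Lemma \ref{Local}, the proposition is now reduced to
\begin{equation}\label{Remainder}
|V(Eu)(z_0)|\lesssim_R\sqrt{a_0w_0}\,\cV u(z_0).
\end{equation}

\emph{The remainder.} For the rest of the proof, constants may depend on $R$. The Weyl symbol of $M$ is $d*K+\theta$, where $\theta=(b-d)*K=O_{z_0}(w_0)$ by \eqref{Monotone}. The contribution of $\theta$ to $E$ is $-(A-R^4)^w\theta^w$. It satisfies \eqref{Remainder} by Lemma \ref{Local}, because $a_0w_0\lesssim\sqrt{a_0w_0}$ by \eqref{aw}. We are left with
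\[
E_0=F(1-\iota\, d*K/R)^w-\alpha H(\ell)^w(d*K)^w.
\]
If $\Delta=\infty$, then $d\equiv\iota R$ and $E_0=0$. Otherwise we show that
\begin{equation}\label{E0}
|V(E_0u)(z_0)|\lesssim\sqrt{a_0\epsilon}\,\la\Delta\ra^{5+2n-N}\cV u(z_0).
\end{equation}
Since $5+2n-N=-N/2$, this and \eqref{Eps} imply \eqref{Remainder}.

The bounded function $R-\iota d$ vanishes for $|z-z_0|\le\Delta-R$. By Peetre's inequality,
\[
1-\iota\, d*K/R=O_{z_0}(\la\Delta\ra^{2n-N}).
\]
Also $f=O_{z_0}(a_0)$. If $z_0$ is not flat, then $\epsilon^{-1}\lesssim\la\Delta\ra^4$, and \eqref{Eps} gives $a_0\lesssim\sqrt{a_0\epsilon}\,\la\Delta\ra^5$. So \eqref{E0} follows from Lemma \ref{Local}.

If $z_0$ is flat, write $d*K=\Phi(\ell)+\theta_1$ with $\theta_1=([\delta]_R-[\ell]_R)*K$. By \eqref{Affine} and Lemma \ref{Profile},
\[
E_0=(f-\alpha\ell)^w\big(1-\iota\Phi(\ell)/R\big)^w-(A-R^4)^w\theta_1^w.
\]
Both $[\delta]_R$ and $[\ell]_R$ equal $\iota R$ for $|z-z_0|\le\Delta-R-1$. Outside this set, $\la z-z_*\ra\lesssim\la z-z_0\ra$, so their difference is $O(\epsilon\la z-z_0\ra^2)$ by \eqref{FlatDelta}. Peetre's inequality therefore gives
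\[
1-\iota\Phi(\ell)/R=O_{z_0}(\la\Delta\ra^{2n-N}),\qquad\theta_1=O_{z_0}(\epsilon\la\Delta\ra^{2+2n-N}).
\]
Moreover, $f-\alpha\ell=O_{z_0}(\sqrt{a_0\epsilon}\,\la\Delta\ra^3)$ by \eqref{FlatF}, and $a_0\epsilon\lesssim\sqrt{a_0\epsilon}\,\la\Delta\ra$ by \eqref{Eps}. Lemma \ref{Local} yields \eqref{E0}.
\end{proof}

\begin{cor}\label{Four}
One can fix $R$, depending only on $n$ and the $C_\beta$, so that for all $t$, all $u\in L^2(\R^n)$, and all moderate weights $\mu$,
\begin{align}
\|Mu\|_\mu&\lesssim\|u\|_\mu,\label{I0}\\
\re\la Fu,Mu\ra&\ge c\|Mu\|_a^2-C\big(\|Mu\|^2+\|u\|_w^2\big),\label{I1}\\
|\la Fu,M^2u\ra|&\lesssim\|Mu\|_a^2+\|u\|_w^2,\label{I2}\\
\|u\|^2&\lesssim\|Mu\|^2+\Lambda\|u\|_w^2.\label{I3}
\end{align}
\end{cor}

\begin{proof}
The symbol $b*K$ and its derivatives are $O(R)$, so \eqref{I0} follows from Lemma \ref{Local}.

Proposition \ref{Division} gives a pointwise lower bound for the real part of $V(Fu+R^4Mu)\overline{V(Mu)}$. Integrating it and using Lemma \ref{Local}, we obtain
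\[
\re\la Fu+R^4Mu,Mu\ra\ge(c-C/R)\|Mu\|_a^2-C_R\|u\|_w\|Mu\|_a,
\]
with $c$ and $C$ independent of $R$. This implies \eqref{I1} for large $R$. In the same way,
\[
|\la Fu,M^2u\ra|\lesssim_R\big(\|Mu\|_a+\|u\|_w\big)\|M^2u\|_a,
\]
and \eqref{I2} follows from \eqref{I0} with $\mu=a$.

To prove \eqref{I3}, put $\sigma=b*K$. Since $d$ is $1$-Lipschitz and $|b-d|\le2$, we have $|\sigma-d|\lesssim1$ and $\sigma-\sigma(z)=O_z(1)$ for every $z$, uniformly in $R$. At points where $|\delta|\ge R/2$, Lemma \ref{Local} therefore gives
\[
\tfrac R4|Vu|\le|V(Mu)|+C\,\cV u.
\]
At the other points, $w\gtrsim_R\Lambda^{-1}$. Indeed, Lemma \ref{Flat} shows that $\omega\gtrsim\Lambda^{-1}$ on the unit ball about any zero of $\delta$. Hence
\[
\|u\|^2\le CR^{-2}\big(\|Mu\|^2+\|u\|^2\big)+C_R\Lambda\|u\|_w^2,
\]
which gives \eqref{I3} for large $R$.
\end{proof}

\subsection{The two energy identities}
An estimate with a loss need not survive bounded perturbations of the operator. We therefore build the commutators with microlocal cutoffs into the statement. Unweighted norms outside time integrals are now those of $L^2(\R^{n+1})$.

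\begin{prop}\label{Cutoff}
Let $\phi$ and $\psi$ be real symbols that are $C^1$ in $t$ with values in $C_b^\infty(\R^{2n})$ and satisfy $|\partial_z^\beta\phi|+|\partial_z^\beta\psi|\le C_\beta\Lambda^{-|\beta|}$. Let $u\in C_c^1((-T,T);L^2(\R^n))$, and set
\[
v=\phi^wu,\qquad g=(D_t+iF)v-\psi^wu.
\]
If $T$ is small enough in terms of $n$ and the $C_\beta$, then $\|v\|^2\lesssim T^2\Lambda\|g\|^2+T\|u\|^2$.
\end{prop}

\begin{proof}
The equation read as an evolution is $v'=Fv+ig+i\psi^wu$. We first bound the contribution of its last term. Let $B$ be $M$ or $M^2$; its Weyl symbol is uniformly bounded in $C_b^\infty$. The gradients of $\phi$ and $\psi$ are $O(\Lambda^{-1})$ in $C_b^\infty$. By the symbolic calculus and the Calder\'on--Vaillancourt theorem,
\[
\phi^wB\psi^w-\psi^wB\phi^w=[\phi^w,B]\psi^w+B[\phi^w,\psi^w]-[\psi^w,B]\phi^w
\]
has norm $O(\Lambda^{-1})$. Consequently, for each $t$,
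\[
|\re\la i\psi^wu,Bv\ra|\lesssim\Lambda^{-1}\|u(t)\|^2.
\]
Define
\[
X=\int\big(\|Mv\|^2+\|v\|_w^2\big)dt,\qquad Y=\|g\|X^{1/2}+\Lambda^{-1}\|u\|^2,
\]
\[
I=-2\re\int\la v',Mv\ra\,dt,\qquad J=\int\|Mv\|_a^2\,dt.
\]
The equation, \eqref{I1}, and \eqref{I2} give
\begin{equation}\label{IJ}
I+cJ\le C(X+Y),\qquad\int|\re\la v',M^2v\ra|\,dt\lesssim J+X+Y.
\end{equation}

To differentiate the multiplier, mollify $b$, $\omega$, and $M$ in $t$ with a nonnegative kernel of width $\tau$. For small $\tau$, the results $b_\tau$, $\omega_\tau$, and $M_\tau$ are defined near the time support of $v$. Then
\[
M_\tau'=\mu_\tau^{\rm Wick},\qquad\mu_\tau=(\partial_tb_\tau)*k\ge\frac{\omega_\tau*k}{2T},
\]
by \eqref{Monotone}. The weight $\mu_\tau$ is moderate uniformly in $t$ and $\tau$, and \eqref{I0} also holds for $M_\tau$. Thus
\begin{equation}\label{Key}
|\la M_\tau'v,M_\tau v\ra|\le\|v\|_{\mu_\tau}\|M_\tau v\|_{\mu_\tau}\lesssim\|v\|_{\mu_\tau}^2.
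\end{equation}
Integrating the derivatives of $\la M_\tau v,v\ra$ and $t\|M_\tau v\|^2$ gives the two identities
\begin{align*}
\int\|v\|_{\mu_\tau}^2\,dt&=-2\re\int\la v',M_\tau v\ra\,dt,\\
\int\|M_\tau v\|^2\,dt&=-2\re\int t\big(\la M_\tau'v,M_\tau v\ra+\la v',M_\tau^2v\ra\big)\,dt.
\end{align*}
Since $M(t)$ is bounded and monotone, $M_\tau(t)\to M(t)$ strongly for almost every $t$. Apply \eqref{Key} in the second identity, and let $\tau\to0$ in both. We obtain
\[
\int\|v\|_w^2\,dt\le2TI,\qquad\int\|Mv\|^2\,dt\lesssim TI+T\int|\re\la v',M^2v\ra|\,dt.
\]
In particular, $I\ge0$. So \eqref{IJ} gives $I+J\lesssim X+Y$, and then $X\lesssim T(X+Y)$. For small $T$, we conclude that
\[
X\lesssim T^2\|g\|^2+T\Lambda^{-1}\|u\|^2.
\]
Finally, $\|v\|^2\lesssim\Lambda X$ by \eqref{I3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Model}]
Take $\phi=1$ and $\psi=0$ in Proposition \ref{Cutoff}, and absorb the last term.
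\end{proof}

\section{Application to local solvability}\label{Application}

The reduction to the model follows the usual lines of \cite{H,D,L06}. We give the details because the argument has to accommodate the loss. For $0<h\le1$, let $\Op_h(\sigma)=\sigma^w(x,hD_x)$ be the semiclassical Weyl quantization. After a dilation, this is the operator with Weyl symbol $\sigma(\sqrt{2\pi h}\,z)$ in the convention of Section \ref{Energy}. Thus Proposition \ref{Cutoff} applies with $\Lambda=h^{-1/2}$.

\subsection{Evolution operators}
Let $q_1,q_2,r\in C_c^\infty(\R\times\R^{2n})$, with $q_1$ and $q_2$ real, and set
\[
L=D_t+h^{-1}\Op_h(q_1+iq_2)+\Op_h(r),
\]
where the quantization is in $x$ only. Let $\kappa_t$ be the Hamilton flow of $q_1$, with $\kappa_0$ the identity.

\begin{prop}\label{Evolution}
Suppose that $q_2(t,\kappa_tz)$ satisfies \eqref{Psi} for small times and for $z$ in a neighborhood $\mathcal U$ of $z_0$. Let $\zeta\in C_c^\infty(\R^{2n})$ equal $1$ near $z_0$. Then there are $T_0,C>0$ and $\zeta_0\in C_c^\infty(\R^{2n})$, equal to $1$ near $z_0$, such that
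\[
h^{1/2}\|\Op_h(\zeta_0)u\|^2\le C\big(\|\Op_h(\zeta)Lu\|^2+Th^{1/2}\|u\|^2+h^2\|u\|^2+h^4\|Lu\|^2\big)
\]
whenever $T\le T_0$ and $u\in C_c^1((-T,T);L^2(\R^n))$.
\end{prop}

\begin{proof}
Let $U(t)$ be the unitary solution of $hD_tU+\Op_h(q_1)U=0$ with $U(0)=I$. For $\sigma\in C_b^\infty$ and $|t|\le1$, Egorov's theorem gives
\begin{equation}\label{Egorov}
U(t)^*\Op_h(\sigma)U(t)=\Op_h(\sigma\circ\kappa_t)+O(h^2)
\end{equation}
in operator norm. This follows by differentiating $U(s)^*\Op_h(\sigma\circ\kappa_t\circ\kappa_s^{-1})U(s)$ in $s$, since $\frac ih[\Op_h(\sigma_1),\Op_h(\sigma_2)]=\Op_h(\{\sigma_1,\sigma_2\})+O(h^2)$. Hence
\[
U^*LU=D_t+ih^{-1}\Op_h(q_2\circ\kappa_t)+\Op_h(\tilde r)+O(h),\qquad\tilde r=r\circ\kappa_t.
\]

Choose a real $\phi_0\in C_c^\infty(\mathcal U)$ that equals $1$ near $z_0$ and is supported in the interior of $\{\zeta=1\}$. Choose $0\le\zeta_1\in C_c^\infty(\mathcal U)$ equal to $1$ near $\supp\phi_0$. Put
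\[
f_0=\zeta_1\cdot(q_2\circ\kappa_t),\qquad\phi=\phi_0\exp\Big(-\int_0^t\im\tilde r\,ds\Big),\qquad\psi=\{f_0,\phi\}-\phi\re\tilde r.
\]
Then $f_0$ satisfies \eqref{Psi} for small times, and $\phi$ and $\psi$ are real. The choice of $\phi$ cancels $\im\tilde r$. Indeed, with $\tilde u=U^*u$,
\[
\big(D_t+ih^{-1}\Op_h(f_0)\big)\Op_h(\phi)\tilde u=\Op_h(\psi)\tilde u+\Op_h(\phi)U^*Lu+O(h)\tilde u.
\]
Proposition \ref{Cutoff} yields
\[
h^{1/2}\|\Op_h(\phi)\tilde u\|^2\lesssim\|\Op_h(\phi)U^*Lu\|^2+h^2\|u\|^2+Th^{1/2}\|u\|^2.
\]
For small $T_0$, we have $\zeta\circ\kappa_t=1$ near $\supp\phi_0$. So \eqref{Egorov} gives
\[
\|\Op_h(\phi)U^*Lu\|\lesssim\|\Op_h(\zeta)Lu\|+h^2\|Lu\|.
\]
Choose $\zeta_0$ so that $\phi\ge\frac12$ on the support of $\zeta_0\circ\kappa_t$ for $|t|\le T_0$. Then \eqref{Egorov} and ellipticity give $\|\Op_h(\zeta_0)u\|\lesssim\|\Op_h(\phi)\tilde u\|+h\|u\|$, which completes the proof.
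\end{proof}

\subsection{Operators of principal type}
Write $\|\cdot\|_{(s)}$ for the norm of $H^s(\R^{n+1})$, and $B_\rho$ for the ball of radius $\rho$ about the origin.

\begin{prop}\label{FirstOrder}
Let $Q$ be a classical first order operator with symbol in $S^1_{1,0}(\R^{n+1}\times\R^{n+1})$ and principal symbol $q$. Suppose that $\bar q$ is of principal type and satisfies $(\Psi)$ over a neighborhood of $0$. Then there are $\rho,C>0$ such that
\[
\|v\|_{(-1/4)}\le C\big(\|Qv\|+\|v\|_{(-1)}\big),\qquad v\in C_c^\infty(B_\rho).
\]
\end{prop}

\begin{proof}
Let $h$ range over $2^{-j}$, $j\ge0$. Take a radial $\vartheta\in C_c^\infty(\R^{n+1}\setminus\{0\})$ equal to $1$ for $\frac14\le|\eta|\le4$, and set
\[
v_h=\vartheta(hD)v,\qquad\mathcal E_h=\|\vartheta(hD)Qv\|+h\|v_h\|+h\|v\|_{(-1)}.
\]
Then $\sum_h\mathcal E_h^2\lesssim\|Qv\|^2+\|v\|_{(-1)}^2$. If $\sigma\in C_c^\infty(T^*\R^{n+1})$ is supported in $\{\frac14<|\eta|<4\}$, the symbolic calculus gives
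\begin{equation}\label{Elliptic}
\|\Op_h(\sigma)Qv\|\lesssim\mathcal E_h,\qquad\text{and}\qquad\|\Op_h(\sigma)v\|\lesssim\mathcal E_h\ \text{ if }q\ne0\text{ on }\supp\sigma.
\end{equation}

Let $\mathcal K=\{(0,\eta):\frac12\le|\eta|\le2\}$. We claim that for each $\gamma\in\mathcal K$ there is $\sigma_\gamma\in C_c^\infty$ with $\sigma_\gamma(\gamma)=1$ such that, for all small $\rho$ and all $v\in C_c^\infty(B_\rho)$,
\begin{equation}\label{Claim}
h^{1/2}\|\Op_h(\sigma_\gamma)v\|^2\le C\rho h^{1/2}\|v_h\|^2+C_\rho\mathcal E_h^2.
\end{equation}
Here $\sigma_\gamma$ and $C$ are independent of $\rho$. If $q(\gamma)\ne0$, this follows from \eqref{Elliptic}.

Suppose that $q(\gamma)=0$. By Euler's identity and the principal type condition, there are orthogonal coordinates $y=(t,x)$, $\eta=(\tau,\xi)$ in which $\tau=0$ and $\partial_\tau q\ne0$ at $\gamma$. Let $z_0$ be the $(x,\xi)$ component of $\gamma$. The Malgrange preparation theorem \cite[Theorem 7.5.5]{H} gives, near $\gamma$,
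\[
c_0q=\tau+q_1(t,x,\xi)+iq_2(t,x,\xi),
\]
where $c_0$ is homogeneous and nonvanishing and $q_1,q_2$ are real. Condition $(\Psi)$, applied to $\overline{c_0q}$, says that $q_2$ does not change sign from $+$ to $-$ along the null bicharacteristics of $\tau+q_1$. This is the hypothesis of Proposition \ref{Evolution}.

By the division theorem \cite[Theorem 7.5.6]{H}, there are smooth functions $c_1$ and $r=r(t,x,\xi)$ such that the semiclassical Weyl symbol of $\Op_h(c_0+hc_1)\,hQ$ near $\gamma$ is
\[
\tau+q_1+iq_2+hr+O(h^2).
\]
Cut off $c_0,c_1,q_1,q_2,r$ without changing them near $\gamma$, and form $L$. If $\sigma$ has small support and equals $1$ near $\gamma$, then
\[
L\Op_h(\sigma)v=\Op_h(c_0+hc_1)\Op_h(\sigma)Qv-i\Op_h(c_0\{q,\sigma\})v+O(\mathcal E_h).
\]

The commutator term can be removed by a cutoff that does not depend on $\tau$. Indeed, a zero of $q$ in $\supp\sigma$ satisfies $\tau=-q_1(t,x,\xi)$. If $(t,x,\xi)$ is close to $(0,z_0)$, such a zero lies in the interior of $\{\sigma=1\}$. So we can choose $\zeta\in C_c^\infty(\R^{2n})$, equal to $1$ near $z_0$, and $T_1>0$ such that $q\ne0$ at all points of $\supp d\sigma$ with $(x,\xi)\in\supp\zeta$ and $|t|\le2T_1$. By \eqref{Elliptic},
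\[
\|\Op_h(\zeta)L\Op_h(\sigma)v\|_{L^2(|t|\le T_1)}\lesssim\mathcal E_h.
\]

Take $\chi\in C_c^\infty((-3,3))$ equal to $1$ on $[-2,2]$, and put $u=\chi(t/\rho)\Op_h(\sigma)v$. Since $v$ is supported in $|t|\le\rho$, both $u-\Op_h(\sigma)v$ and its image under $L$ are $O_\rho(h^\infty)\|v\|_{(-1)}$. Thus, for $3\rho\le T_1$,
\[
\|\Op_h(\zeta)Lu\|+h\|u\|+h^2\|Lu\|\le C_\rho\mathcal E_h,\qquad\|u\|\le C(\|v_h\|+\mathcal E_h).
\]
Apply Proposition \ref{Evolution} with $T=3\rho$, and choose $\sigma_\gamma$ supported in the interior of the set where $\sigma=\zeta_0=1$. Then
\[
\|\Op_h(\sigma_\gamma)v\|\le C\|\Op_h(\zeta_0)u\|+C_\rho\mathcal E_h,
\]
and \eqref{Claim} follows.

Finitely many of the sets $\{\sigma_\gamma\ne0\}$ cover $\mathcal K$. They then cover $\overline{B_{2\rho_0}}\times\{\frac12\le|\eta|\le2\}$ for some $\rho_0>0$. Choose a real $\vartheta_0\in C_c^\infty$ supported in this annulus with $\sum_h\vartheta_0(h\eta)^2=1$ for $|\eta|\ge1$. For $\rho\le\rho_0$, ellipticity gives
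\[
\|\vartheta_0(hD)v\|\lesssim\sum_\gamma\|\Op_h(\sigma_\gamma)v\|+\mathcal E_h.
\]
Summing \eqref{Claim} over $h$, we obtain
\[
\|v\|_{(-1/4)}^2\le C\rho\|v\|_{(-1/4)}^2+C_\rho\big(\|Qv\|^2+\|v\|_{(-1)}^2\big).
\]
It remains to choose $\rho$ with $C\rho\le\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Take $y_0=0$. Multiplying $P$ on the left by a cutoff equal to $1$ near $0$, we may assume that its kernel has compact support in $\Omega\times\Omega$. The operator
\[
Q=\la D\ra^{5/4-s-m}P^*\la D\ra^{s-1/4}
\]
has order one and principal symbol $\bar p|\eta|^{1-m}$, so Proposition \ref{FirstOrder} applies. Let $\chi\in C_c^\infty(B_\rho)$ equal $1$ on $B_{\rho/2}$. For $u\in C_c^\infty(B_{\rho/4})$, apply the proposition to $v=\chi\la D\ra^{1/4-s}u$. This differs from $\la D\ra^{1/4-s}u$ by a smoothing operator applied to $u$. Hence
\begin{equation}\label{Almost}
\|u\|_{(-s)}\lesssim\|P^*u\|_{(5/4-s-m)}+\|u\|_{(-s-3/4)}.
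\end{equation}

The last term can be omitted if $u$ is supported in a small enough ball $U$. Otherwise there are $u_j\in C_c^\infty(B_{1/j})$ with $\|u_j\|_{(-s)}=1$ and $\|P^*u_j\|_{(5/4-s-m)}\to0$. By Rellich's theorem and \eqref{Almost}, a subsequence converges in $H^{-s-3/4}$ to some $u\ne0$ with $\supp u=\{0\}$ and $P^*u=0$. The Fourier transform of $u$ is a polynomial; let $c(\eta)$ be its leading homogeneous part. Testing $P^*u=0$ against $\chi(y)e^{i\lambda y\cdot\eta}$ and letting $\lambda\to\infty$ gives $c(\eta)\overline{p(0,\eta)}=0$ for all $\eta\ne0$. Thus $p(0,\cdot)\equiv0$, which contradicts the principal type condition.

We have proved that
\[
\|u\|_{(-s)}\lesssim\|P^*u\|_{(5/4-s-m)},\qquad u\in C_c^\infty(U).
\]
Given $g\in H^s_{\rm loc}(\Omega)$, the Hahn--Banach theorem applied to $P^*u\mapsto\la u,g\ra$ produces $u_0\in H^{s+m-5/4}$ with $Pu_0=g$ in $U$.
\end{proof}

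\end{document}
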